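\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{cons}[thm]{Construction}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfA}{\mathfrak{A}}
\newcommand{\mfU}{\mathfrak{U}}
\newcommand{\mfX}{\mathfrak{X}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\ra}{\rightarrow}
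\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}
\title{A non-archimedean version of Gromov's immersion problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the analogue, for affinoid spaces in residue characteristic $p$, of Gromov's question whether a parallelizable Stein manifold is \'etale over affine space. The answer is negative in every dimension, and it becomes positive on a finite \'etale cover. More precisely, a connected smooth affinoid of dimension $d$ shares a finite \'etale cover with the polydisc if and only if $[\Omega^1]-d$ is torsion in $K_0$. In particular, any two connected smooth affinoid curves over $\CC_p$ have a common finite \'etale cover.
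\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By a theorem of Gunning and Narasimhan \cite{gn}, every open Riemann surface carries a holomorphic function without critical points. Gromov \cite{gromov} asked whether every Stein manifold of dimension $d$ with trivial cotangent bundle admits a local biholomorphism to $\CC^d$. Forstneri\v{c} \cite{forst} constructed submersions from such manifolds to $\CC^{d-1}$.

This paper treats the same question for smooth affinoid spaces over a complete, algebraically closed field $C$ of residue characteristic $p>0$. Global \'etale coordinates have strong consequences there. Adapting a method of Kedlaya \cite{kedlaya}, Achinger \cite{achinger} turns an \'etale map to the polydisc $\B^d$ into a finite \'etale one. Hansen and Zavyalov \cite{hz} prove a local weight-monodromy theorem for formal models whose generic fibers admit such maps, \'etale locally on the model. In both works the existence of the coordinates is a hypothesis. Our main result decides exactly when they exist on a finite \'etale cover.

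\begin{thm*}[\ref{main}]
Let $U$ be a connected smooth affinoid of dimension $d$ over $C$. The following are equivalent.
\begin{enumerate}
\item The spaces $U$ and $\B^d$ have a common finite \'etale cover.
\item Some finite \'etale cover of $U$ admits an \'etale map to $\A^d$.
\item The class $[\Omega^1_U]-d$ is torsion in $K_0(U)$.
\end{enumerate}
If $\Omega^1_U$ is free, the common cover can be chosen of $p$-power degree over $U$.
\end{thm*}

Over $\CC_p$ the third condition holds for every curve, and for a surface it means that the canonical bundle is torsion (Corollary \ref{lowdim}). Hence the \'etale fundamental groups of any two connected smooth affinoid curves over $\CC_p$ have isomorphic open subgroups.

The cover cannot be dispensed with. The Cartier operator $\Car$ of the reduction gives an obstruction, and for curves with good reduction there is no other.

\begin{thm*}[\ref{obstruction}, \ref{counter}, \ref{curves}]
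Let $U$ be a smooth affinoid of dimension $d\geq1$ with good reduction $\bar U$. If $U$ is \'etale over $\A^d$, then $\bar U$ has a nowhere vanishing $d$-form killed by a power of $\Car$, and by $\Car$ itself if $\car C=p$. The converse holds for $d=1$. For every $d\geq 1$ there is a $U$ with $\Omega^1_U$ free which admits no \'etale map to $\A^d$.
\end{thm*}

For instance, if $p\neq2,5$, the affinoid $y^2=x^5+1$, $|x|\leq1$ is \'etale over the line over $\CC_p$ exactly when $p\not\equiv1\pmod 5$. Over the tilt $\CC_p^\flat$ this happens exactly when $p\equiv2,4\pmod5$. We also deduce that the hypothesis of \cite{hz} can fail for a plane curve (Corollary \ref{hzcor}).

We do not know a printed formulation of the non-archimedean question, and nothing here bears on the complex one. We also leave open which affinoids are \'etale over $\A^d$ without a cover, outside the case of curves with good reduction.

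\vspace{0.3cm}

Here is an outline of the proof of the main theorem. Let $q$ be a large power of $p$ and let $\delta$ be a small scalar. The equation $u^q-\delta u=a$ defines a finite \'etale cover on which $u^q$ is close to $a$, while $d(u^q)$ is close to zero. So, on a cover, the coefficients of a $1$-form can be treated as constants, and the form is close to an exact one. Together with the implicit function theorem, this lets us prescribe the derivative of a map almost freely while hardly moving the map (Theorem \ref{hprinciple}). We apply this to a Noether normalization.

It remains to make the cotangent bundle free. We first do so on a ramified cover given by monic equations $P(z)=0$, using rigidity in $K$-theory \cite{gabber,suslin83} and Suslin's theorem on unimodular rows \cite{suslin77}. We then replace these equations by $P(u^q)=\delta u$. The new cover is \'etale, and it is close enough to the old one for the trivialization to persist.

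Two of the devices above are well known. The use of $p$-th powers to control a map separately from its derivative goes back to Abhyankar and underlies \cite{kedlaya,achinger}. Equations such as $u^q-\delta u=a$ are a familiar source of approximate $p$-th roots in the theory of perfectoid rings. What is added here is the approximation of arbitrary first-order data and of ramified covers, and the resulting classification.

\vspace{0.3cm}

Section \ref{gen} fixes the conventions, and Section \ref{approx} contains the approximation results. Section \ref{bundles} determines the vector bundles that become free on a finite \'etale cover. Section \ref{cartier} treats the obstruction, and Section \ref{mainsec} proves the main theorem. The appendix contains the form of the implicit function theorem that we need.

\section{Generalities on affinoid spaces}\label{gen}

\begin{assu}
The field $C$ is algebraically closed and complete for a non-trivial non-archimedean absolute value. Its valuation ring is $C^\circ$, and its residue field $k$ has characteristic $p>0$. We allow $\car C=0$ and $\car C=p$. The absolute value of an integer is taken in $C$, so $|p^e|\ra0$ in both cases.
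\end{assu}

We follow the terminology of \cite{BGR}. For an affinoid algebra $A$ we write $|\cdot|$ for the spectral seminorm, $A^\circ$ for its unit ball and $\Omega_A$ for the module of continuous differentials. Homomorphisms do not increase $|\cdot|$. If $|a|<1$, then $1+a$ is a unit of $A^\circ$. The seminorm of a tuple is the maximum of the seminorms of its entries.

Smooth affinoids are assumed to have pure dimension. A map $\psi\colon U\ra V$ of smooth spaces of the same dimension is \'etale if and only if $\psi^*\Omega^1_V\ra\Omega^1_U$ is surjective. For $U=\Sp A$ we put $K_0(U)=K_0(A)$.

\begin{dfn}
An \emph{\'etale cover} is a finite \'etale surjective map. Its source need not be connected. Two connected smooth affinoids are \emph{commensurable} if they have a common \'etale cover.
\end{dfn}

Taking fiber products shows that commensurability is an equivalence relation.

\begin{cons}\label{norm}
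Let $A$ be smooth. Fix a decomposition $A^r=\Omega_A\oplus Q$. For an affinoid $A$-algebra $B$, let $\|\cdot\|$ be the restriction to $B\otimes_A\Omega_A$ of the seminorm of $B^r$. If $B$ is \'etale over $A$, this is a seminorm on $\Omega_B$. Differentials on a cover will always be measured in this way, against the fixed base $A$.
\end{cons}

\begin{lemma}\label{open}
Let $\theta_1,\ldots,\theta_n$ generate $\Omega_A$. There is an $\eta>0$ such that, for every affinoid $A$-algebra $B$, any elements $\theta'_i\in B\otimes_A\Omega_A$ with $\|\theta'_i-\theta_i\|<\eta$ generate $B\otimes_A\Omega_A$.
\end{lemma}

\begin{proof}
Let $\Theta\colon A^n\ra\Omega_A$ be the surjection given by the $\theta_i$, and define $\Theta'$ likewise. Choose a section $s$ of $\Theta$ and extend it by zero on $Q$. If $\eta$ is small in terms of $s$, all entries of the matrix of $(\Theta'-\Theta)s\colon B^r\ra B^r$ have seminorm less than $1$. Then $\id+(\Theta'-\Theta)s$ has invertible determinant. This map is $\Theta's$ on $B\otimes\Omega_A$ and the identity on $B\otimes Q$, so $\Theta'$ is surjective.
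\end{proof}

\begin{lemma}\label{finite}
Let $f,f'\in(B^\circ)^n$ with $|f-f'|<1$. If $f\colon\Sp B\ra\B^n$ is finite, then so is $f'$.
\end{lemma}

\begin{proof}
The two maps have the same reduction. A map of affinoids is finite if and only if its reduction is finite \cite[Theorem 6.3.5/1]{BGR}.
\end{proof}

\section{Approximation results on \'etale covers}\label{approx}

In this section $U=\Sp A$ is a smooth affinoid.

\begin{dfn}
A \emph{monic tower} over $A$ is a sequence $P=(P_1,\ldots,P_n)$ in which $P_j\in A[z_1,\ldots,z_j]$ is monic in $z_j$, of degree $m_j\geq1$. It is \emph{integral} if all its coefficients lie in $A^\circ$.
\end{dfn}

The algebra $A[z]/(P)$ is finite free over $A$, and may be ramified or non-reduced. We first show that its equations have approximate solutions on \'etale covers.

\begin{prop}\label{tower}
Let $P$ be an integral monic tower. Let $\delta\in C$ satisfy $0<|\delta|<1$, and let $q>1$ be a power of $p$ with $|q|\leq|\delta|^2$. Put
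\[
B=A[u_1,\ldots,u_n]\big/\big(P_j(u_1^q,\ldots,u_j^q)-\delta u_j\big)_{1\leq j\leq n}.
\]
Then $\Sp B\ra U$ is an \'etale cover of degree $q^n\prod m_j$. The elements $u_j$ and $z_j=u_j^q$ lie in $B^\circ$, and $|P_j(z)|\leq|\delta|$.
\end{prop}

\begin{proof}
The $j$-th equation is monic in $u_j$ of degree $qm_j>1$. Hence $B$ is free of the stated rank, and is therefore affinoid. By induction, $u_j$ is a root of a monic polynomial with coefficients in $B^\circ$, so $|u_j|\leq1$. It follows that $|P_j(z)|=|\delta u_j|\leq|\delta|$.

The Jacobian matrix of the equations with respect to $u$ is triangular, with diagonal entries
\[
qu_j^{q-1}\frac{\partial P_j}{\partial z_j}(z)-\delta=-\delta\Big(1-\frac q\delta\,u_j^{q-1}\frac{\partial P_j}{\partial z_j}(z)\Big).
\]
These are units because $|q/\delta|<1$. So $B$ is \'etale over $A$.
\end{proof}

\begin{cor}\label{constants}
Let $a_1,\ldots,a_n\in A^\circ$ and $0<|\delta|<1$. There are an \'etale cover $\Sp B\ra U$ of $p$-power degree and elements $z_j\in B^\circ$ such that
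\[
|z_j-a_j|\leq|\delta|,\qquad \|dz_j\|\leq|\delta|\,\|da_j\|.
\]
\end{cor}

\begin{proof}
Apply Proposition \ref{tower} to $P_j=z_j-a_j$. Differentiating $u_j^q-\delta u_j=a_j$ gives
\[
dz_j=\frac{qu_j^{q-1}}{qu_j^{q-1}-\delta}\,da_j.
\]
The coefficient has seminorm at most $|q/\delta|\leq|\delta|$.
\end{proof}

\begin{prop}\label{jets}
Let $f_1,\ldots,f_n\in A$, let $\theta_1,\ldots,\theta_n\in\Omega_A$ and let $\eta>0$. There are an \'etale cover $\Sp B\ra U$ of $p$-power degree and elements $F_i\in B$ such that
\[
|F_i-f_i|<\eta,\qquad\|dF_i-\theta_i\|<\eta.
\]
\end{prop}

\begin{proof}
Choose affinoid generators $b_1,\ldots,b_m\in A^\circ$. Their differentials generate $\Omega_A$, so we can write
\[
\theta_i-df_i=\lambda\sum_j a_{ij}\,db_j
\]
with $\lambda\in C$ and $a_{ij}\in A^\circ$. Let $M$ bound all the numbers $\|da_{ij}\|$ and $\|db_j\|$. Apply Corollary \ref{constants} to the $a_{ij}$ and the $b_j$ together, and call the resulting elements $z_{ij}$ and $w_j$. Put
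\[
F_i=f_i+\lambda\sum_jz_{ij}(b_j-w_j).
\]
Then $|F_i-f_i|\leq|\lambda\delta|$. Moreover
\[
dF_i-\theta_i=\lambda\sum_j\Big((z_{ij}-a_{ij})\,db_j-z_{ij}\,dw_j+(b_j-w_j)\,dz_{ij}\Big),
\]
which has seminorm at most $M|\lambda\delta|$. Neither $M$ nor $\lambda$ depends on $\delta$, so it suffices to take $\delta$ small.
\end{proof}

We now allow an arbitrary smooth target. In the following statement, no relation is assumed between $\theta$ and the derivative of $\phi$.

\begin{thm}\label{hprinciple}
Let $V\subset\B^n$ be a smooth closed subspace, with coordinates $y_1,\ldots,y_n$. Let $\phi\colon U\ra V$ be a map, let $\theta\colon\phi^*\Omega^1_V\ra\Omega^1_U$ be $\mcO_U$-linear and let $\eta>0$. There are an \'etale cover $U'\ra U$ of $p$-power degree and a map $\psi\colon U'\ra V$ such that, for all $i$,
\[
|\psi^*y_i-\phi^*y_i|<\eta,\qquad\|d(\psi^*y_i)-\theta(dy_i)\|<\eta.
\]
If $\theta$ is an isomorphism and $\eta$ is small enough, then $\psi$ is \'etale. If $\phi$ is finite and $\eta\leq1$, then $\psi$ is finite.
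\end{thm}

\begin{proof}
Let $N=\{|g|\leq|c|\}$ and $\rho=(\rho_1,\ldots,\rho_n)\colon N\ra V$ be the neighborhood of $V$ and the retraction of Proposition \ref{retraction}. Put $f_i=\phi^*y_i$ and $\theta_i=\theta(dy_i)$. Apply Proposition \ref{jets} with a bound $\eta'<|c|$, obtaining $U'=\Sp B$ and $F\in(B^\circ)^n$. Since $g(f)=0$ and $g$ has coefficients in $C^\circ$, we have $|g(F)|\leq|F-f|<|c|$. Thus $F$ maps $U'$ into $N$. We put $\psi=\rho\circ F$.

The function $\rho_i$ restricts to $y_i$ on $V$. Hence $dy_i=\sum_j(\partial_j\rho_i)\,dy_j$ in $\Omega^1_V$, and
\[
f_i=\rho_i(f),\qquad\theta_i=\sum_j(\partial_j\rho_i)(f)\,\theta_j.
\]
On the other hand,
\[
\psi^*y_i=\rho_i(F),\qquad d(\psi^*y_i)=\sum_j(\partial_j\rho_i)(F)\,dF_j.
\]
By Lemma \ref{lipschitz}, the differences between the two displays are bounded by $M\eta'$, with $M$ independent of $B$ and $\eta'$. This gives the estimates for $\eta'$ small.

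If $\theta$ is an isomorphism, then $\dim U=\dim V$ and the $\theta_i$ generate $\Omega_A$. For small $\eta$, Lemma \ref{open} shows that the $d(\psi^*y_i)$ generate $\Omega_B$, so $\psi$ is \'etale. The last assertion follows from Lemma \ref{finite}.
\end{proof}

\section{Vector bundles on \'etale covers}\label{bundles}

In this section $U=\Sp A$ is smooth and connected, of dimension $d$. So $A$ is a regular noetherian domain.

\begin{cons}
Put $T_0=A$. Let $T_{m+1}$ be obtained from $T_m$ by adjoining, for each monic $P\in T_m[z]$ of positive degree, a variable $z_P$ subject to $P(z_P)=0$. Let $T=\varinjlim T_m$. Then $T$ is \emph{absolutely integrally closed}: every monic polynomial of positive degree over $T$ has a root in $T$. Each relation involves only finitely many earlier variables. Therefore $T$ is a filtered colimit of algebras $A[z]/(P)$ attached to monic towers.
\end{cons}

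We will use the following known results.

\begin{thm}\label{known}\
\begin{enumerate}
\item (\cite{stacks}) Let $T$ be an absolutely integrally closed ring. Its local rings are strictly henselian, with algebraically closed residue fields. For every finite abelian group $G$ and every $s>0$, one has $H^s_{\mathrm{\acute et}}(\Spec T,G)=0$.
\item (\cite{gabber,suslin83,suslin84}) Let $R$ be a henselian local $C$-algebra with algebraically closed residue field, and let $n$ be invertible in $C$. For $t\geq1$ the map $K_t(C;\Z/n)\ra K_t(R;\Z/n)$ is an isomorphism. These groups are finite, and they vanish for odd $t$.
\item (\cite[Theorem 10.3]{tt}) For a noetherian scheme $X$ of dimension $d$, there is a spectral sequence
\[
H^s_{\mathrm{Zar}}(X,\mcK_t(\Z/n))\Rightarrow K_{t-s}(X;\Z/n),
\]
concentrated in $0\leq s\leq d$. Here $K$-theory is non-connective and $\mcK_t(\Z/n)$ is the sheaf associated with $K_t(-;\Z/n)$.
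\item (\cite{suslin77}) If $(a_0,\ldots,a_r)$ is a unimodular row over a commutative ring, then $(a_0,a_1,a_2^2,\ldots,a_r^r)$ is the first row of an invertible matrix.
\end{enumerate}
\end{thm}

\begin{prop}\label{torsion}
Every torsion element of $K_0(A)$ maps to zero in $K_0(T)$.
\end{prop}

\begin{proof}
It suffices to treat elements whose order is invertible in $C$ and, when $\car C=p$, elements of $p$-power order.

{\it Step 1}: Let $n$ be invertible in $C$. We show that $K_0(T)$ has no $n$-torsion. The ring $T$ is a filtered colimit of noetherian rings of dimension $d$. Both $K$-theory and Zariski cohomology commute with this colimit. So the spectral sequence of Theorem \ref{known}(3) also exists for $\Spec T$, with the same bounds on $s$.

By Theorem \ref{known}(1) and (2), for $t\geq1$ the sheaf $\mcK_t(\Z/n)$ on $\Spec T$ is constant and finite, and it is zero for $t=1$. The local rings of $T$ are strictly henselian, so Zariski and \'etale cohomology agree for constant coefficients. Therefore
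\[
H^s_{\mathrm{Zar}}(\Spec T,\mcK_{s+1}(\Z/n))=0\quad\text{for all }s\geq0.
\]
Hence $K_1(T;\Z/n)=0$. This group surjects onto the $n$-torsion of $K_0(T)$.

{\it Step 2}: Let $\car C=p$ and let $\alpha\in K_0(A)$ satisfy $p^e\alpha=0$. As $A$ is regular, $K_0(A)$ is the Grothendieck group of finite $A$-modules. Let $\Fil^j$ be the subgroup generated by the classes $[A/\mfp]$ with $\mfp$ a prime of height at least $j$. Then $\Fil^{d+1}=0$. Also $\alpha\in\Fil^1$, because $\alpha$ has rank zero.

The map $\Phi\colon a\mapsto a^{p^e}$ is flat, again by regularity. If $\mfp$ has height $j$, the module $\Phi^*(A/\mfp)$ is supported on $V(\mfp)$ and has length $p^{ej}$ at $\mfp$. So $\Phi^*$ preserves the filtration and acts by $p^{ej}$ on $\Fil^j/\Fil^{j+1}$. For $j\geq1$ it thus sends the $p^e$-torsion of $\Fil^j$ into the $p^e$-torsion of $\Fil^{j+1}$. We conclude that $(\Phi^*)^d\alpha=0$.

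The ring $T_{\mathrm{red}}$ is perfect, so $\Phi^*$ is bijective on $K_0(T_{\mathrm{red}})=K_0(T)$. The image of $\alpha$ in this group is therefore zero.
\end{proof}

\begin{lemma}\label{stablyfree}
Every finite stably free $T$-module is free.
\end{lemma}

\begin{proof}
By induction it suffices to show that every unimodular row $(b_0,\ldots,b_r)$ over $T$ is the first row of an invertible matrix. Put $a_0=b_0$ and choose $a_j\in T$ with $a_j^j=b_j$ for $j\geq1$. The row $(a_0,\ldots,a_r)$ is unimodular, and Theorem \ref{known}(4) applies.
\end{proof}

\begin{thm}\label{virtfree}
A finite projective $A$-module $E$ of rank $r$ becomes free on an \'etale cover of $U$ if and only if $\alpha=[E]-r$ is torsion in $K_0(A)$.
\end{thm}

\begin{proof}
Suppose that $E$ becomes free on an \'etale cover $\Sp B$ of degree $m$. The projection formula gives $[B]\alpha=0$. The element $m-[B]$ has rank zero, so it is nilpotent in $K_0(A)$. Hence a power of $m$ kills $\alpha$.

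Conversely, suppose that $\alpha$ is torsion. By Proposition \ref{torsion} and Lemma \ref{stablyfree}, the module $T\otimes_AE$ is free. So $E$ becomes free over $D=A[z]/(P)$ for some monic tower $P$. We may assume that $P$ is integral. Indeed, we can replace $P_j$ by
\[
\lambda_j^{m_j}P_j(z_1/\lambda_1,\ldots,z_j/\lambda_j),
\]
where the scalars $\lambda_1,\lambda_2,\ldots\in C^\times$ are chosen one after the other, each small enough.

Lift a basis of $D\otimes_AE$ to elements $e_1,\ldots,e_r$ of $A[z]\otimes_AE$. Their exterior product generates $D\otimes_A\det E$. So there are $\ell\in A[z]\otimes_A(\det E)^\vee$ and $h_j\in A[z]$ such that
\begin{equation}\label{det}
\ell(e_1\wedge\cdots\wedge e_r)=1+\sum_jh_jP_j.
\end{equation}
Let $M\geq1$ bound the coefficients of the $h_j$. Apply Proposition \ref{tower} with $|\delta|<M^{-1}$. We obtain an \'etale cover $\Sp B$ and a tuple $z$ in $B^\circ$ at which the right side of \eqref{det} is a unit. The values of $e_1,\ldots,e_r$ at $z$ are then a basis of $B\otimes_AE$.
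\end{proof}

\section{The Cartier obstruction}\label{cartier}

We now consider \'etale maps defined on $U$ itself. The next statement is the argument of Kedlaya and Achinger \cite{kedlaya,achinger}, which we include for our class of fields.

\begin{prop}\label{makefinite}
A smooth affinoid $U$ which is \'etale over $\A^d$ admits a finite \'etale map to $\B^d$.
\end{prop}

\begin{proof}
Let $f\colon U\ra\A^d$ be \'etale, scaled so that $|f|<1$. Let $g\colon U\ra\B^d$ be a Noether normalization, and put $F_i=g_i^q+f_i$ with $q$ a power of $p$. The map $F$ is finite by Lemma \ref{finite}. Since $\|dF_i-df_i\|\leq|q|\,\|dg_i\|$, it is \'etale for large $q$ by Lemma \ref{open}.
\end{proof}

\begin{dfn}
We say that $U=\Sp A$ has \emph{good reduction} if $A=\mfA\otimes_{C^\circ}C$, where $\Spf\mfA$ is a smooth formal $C^\circ$-scheme with connected special fiber $\bar U$.
\end{dfn}

\begin{lemma}\label{normalize}
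Let $U$ have good reduction and let $L$ be an invertible $\mfA$-module. Every generator $\omega$ of $A\otimes_{\mfA}L$ has a scalar multiple which generates $L$.
\end{lemma}

\begin{proof}
Cover $\Spf\mfA$ by non-empty affine opens $\Spf\mfA_i$ on which $L$ has a generator $e_i$, and write $\omega=h_ie_i$. The special fiber is integral. So the spectral norm on $\mfA_i\otimes C$ is multiplicative, takes values in $|C|$, has unit ball $\mfA_i$, and is preserved by restriction to non-empty formal opens. In particular $|h_i|$ does not depend on $i$, and after scaling it equals $1$. Then $|h_i^{-1}|=1$ as well, so $h_i$ is a unit of $\mfA_i$.
\end{proof}

The Cartier operator $\Car$ is a $p^{-1}$-linear endomorphism of the module of $d$-forms on $\bar U$. In formal coordinates $t_1,\ldots,t_d$ at a closed point, with $\frac{dt}{t}=\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_d}{t_d}$, it is given by
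\begin{equation}\label{car}
\Car\Big(\sum_{n\in\Z_{>0}^d}c_nt^n\frac{dt}t\Big)=\sum_{n\in\Z_{>0}^d}c_{pn}^{1/p}\,t^n\frac{dt}t.
\end{equation}
On a smooth affine curve its kernel consists of the exact forms, and $\Car(g^{p-1}dg)=dg$.

\begin{thm}\label{obstruction}
Let $U$ have good reduction and dimension $d\geq1$, and suppose that $U$ is \'etale over $\A^d$. Then $\bar U$ has a nowhere vanishing $d$-form $\bar\omega$ with $\Car^e\bar\omega=0$ for some $e\geq1$. If $\car C=p$, one can take $e=1$.
\end{thm}

\begin{proof}
Let $f\colon U\ra\A^d$ be \'etale. By Lemma \ref{normalize} we may scale $f_1$ so that $\omega=df_1\wedge\cdots\wedge df_d$ generates $\Omega^d_{\mfA}$. Its reduction $\bar\omega$ vanishes nowhere.

Choose a $C^\circ$-point of $\Spf\mfA$ and coordinates $t_1,\ldots,t_d$ along it. Taylor expansion gives a map $\mfA\ra C^\circ[[t]]$ lifting the embedding $\mcO(\bar U)\subset k[[t]]$. In particular, the expansion of an element of $A$ has bounded coefficients. So the coefficients of $\beta=f_1\,df_2\wedge\cdots\wedge df_d$ are bounded by some $M$. Write
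\[
\omega=d\beta=\sum_nc_nt^n\frac{dt}t.
\]
Each $c_n$ is a sum of terms $\pm n_ib$, with $b$ a coefficient of $\beta$. Hence $|c_n|\leq M\max_i|n_i|$. Choose $e\geq1$ with $M|p^e|<1$; in characteristic $p$ we can take $e=1$. Then $c_{p^en}$ reduces to zero for every $n$. By \eqref{car}, the expansion of $\Car^e\bar\omega$ vanishes, and so does the form itself.
\end{proof}

\begin{cor}\label{counter}
For every $d\geq1$ there is an affinoid $U$ of dimension $d$, with good reduction and with $\Omega^1_U$ free, which admits no \'etale map to $\A^d$.
\end{cor}

\begin{proof}
Let $E$ be an ordinary elliptic curve over $k$, with origin $O$. Lift an affine Weierstrass equation of $E$ to $C^\circ$, and let $U_1\subset\B^2$ be the affinoid that it defines. The invariant differential generates $\Omega^1_{U_1}$, so $U=U_1^d$ has free cotangent bundle.

A unit on $E\setminus\{O\}$ is constant, because its divisor has degree zero and is supported at one point. Hence units on $\bar U=(E\setminus\{O\})^d$ are constant. The nowhere vanishing $d$-forms on $\bar U$ are therefore the non-zero multiples of the invariant form. Since $E$ is ordinary, $\Car$ sends this form to a non-zero multiple of itself. Now apply Theorem \ref{obstruction}.
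\end{proof}

\begin{thm}\label{curves}
Let $U$ be an affinoid curve with good reduction. The following are equivalent.
\begin{enumerate}
\item There is a finite \'etale map $U\ra\B^1$.
\item There is an \'etale map $U\ra\A^1$.
\item The curve $\bar U$ has a nowhere vanishing $1$-form which is killed by a power of $\Car$ if $\car C=0$, and by $\Car$ if $\car C=p$.
\end{enumerate}
\end{thm}

\begin{proof}
In view of Proposition \ref{makefinite} and Theorem \ref{obstruction}, it remains to deduce (2) from (3). Let $\bar\omega$ be as in (3). It suffices to find $f\in A$ such that $df$ lies in $\Omega_{\mfA}$ and reduces to $\bar\omega$, since $df$ is then a generator. If $\car C=p$, then $\bar\omega=dg$ and we take for $f$ any lift of $g$.

Suppose that $\car C=0$. We claim that every form $\bar\omega$ killed by $\Car^e$ can be written as
\[
\bar\omega=\sum_{j=0}^{e-1}g_j^{p^j-1}dg_j\qquad\text{with }g_j\in\mcO(\bar U).
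\]
This is clear for $e=0$. For $e\geq1$, induction gives $\Car\bar\omega=\sum_{j=1}^{e-1}g_j^{p^{j-1}-1}dg_j$. We have $\Car(g^{p^j-1}dg)=g^{p^{j-1}-1}dg$ for $j\geq1$. So $\bar\omega-\sum_{j=1}^{e-1}g_j^{p^j-1}dg_j$ is killed by $\Car$, and equals $dg_0$ for some $g_0$. This proves the claim.

Lift each $g_j$ to $G_j\in\mfA$ and put $f=\sum_jp^{-j}G_j^{p^j}$. Then $df=\sum_jG_j^{p^j-1}dG_j$ has the required reduction.
\end{proof}

\begin{exm}
Let $p\neq2,5$ and let $U\subset\B^2$ be given by $y^2=x^5+1$. The reduction has one point at infinity, so its nowhere vanishing forms are the non-zero multiples of $\omega=dx/y$. For $i=0,1$ we have
\[
\Car(x^i\omega)=y^{-1}\Car\big(x^i(x^5+1)^{(p-1)/2}dx\big).
\]
Only the monomials $x^{p-1}$ and $x^{2p-1}$ can contribute, and the binomial coefficients that occur are non-zero modulo $p$. There are three cases.
\begin{itemize}
\item If $p\equiv1\pmod5$, then $\Car\omega$ is a non-zero multiple of $\omega$.
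\item If $p\equiv2,4\pmod5$, then $\Car\omega=0$.
\item If $p\equiv3\pmod5$, then $\Car\omega$ is a non-zero multiple of $x\omega$, and $\Car(x\omega)=0$.
\end{itemize}
In the last case $U$ is a finite \'etale cover of the disc over $\CC_p$, but not over $\CC_p^\flat$.
\end{exm}

The local weight-monodromy theorem of \cite{hz} assumes that every point of the formal model has an \'etale neighborhood whose generic fiber is \'etale over a polydisc. This can fail even when the cotangent bundle is free.

\begin{cor}\label{hzcor}
Let $p\geq5$, and let $a,b\in\Z_p$ be such that $y^2=x^3+ax+b$ reduces to an ordinary elliptic curve. Put
\[
\mfX=\Spf\Z_p\langle x,y\rangle/(y^2-x^3-p^4ax-p^6b).
\]
No \'etale neighborhood $\mfU$ of the cusp of the special fiber has a generic fiber that is \'etale over the disc.
\end{cor}

\begin{proof}
Extend scalars to $\CC_p$. Let $U_1$ be the affinoid $y^2=x^3+ax+b$, with its smooth model $\Spf\mfA$. The map $(x,y)\mapsto(p^2x,p^3y)$ from $\Spf\mfA$ to $\mfX$ is an open immersion on generic fibers, and it contracts the special fiber to the cusp. It therefore lifts to $\mfU$, and the lift is \'etale on generic fibers. By the proof of Corollary \ref{counter}, the affinoid $U_1$ is not \'etale over the line. So neither is the generic fiber of $\mfU$.
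\end{proof}

\section{The main theorem}\label{mainsec}

\begin{thm}\label{main}
Let $U$ be a connected smooth affinoid of dimension $d$ over $C$. The following are equivalent.
\begin{enumerate}
\item The space $U$ is commensurable with $\B^d$.
\item Some \'etale cover of $U$ admits an \'etale map to $\A^d$.
\item The class $[\Omega^1_U]-d$ is torsion in $K_0(U)$.
\end{enumerate}
If $\Omega^1_U$ is free, the common cover in (1) can be chosen of $p$-power degree over $U$.
\end{thm}

\begin{proof}
Clearly (1) implies (2). Under (2), the bundle $\Omega^1_U$ becomes free on an \'etale cover, so (3) follows from Theorem \ref{virtfree}.

Suppose now that $\Omega^1_U$ is free. Choose a Noether normalization $\phi\colon U\ra\B^d$ and an isomorphism $\theta\colon\phi^*\Omega^1_{\B^d}\ra\Omega^1_U$. Theorem \ref{hprinciple} provides an \'etale cover $U'\ra U$ of $p$-power degree and a finite \'etale map $U'\ra\B^d$. The latter is surjective because $\B^d$ is connected. This proves the last assertion.

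Finally, assume (3). By Theorem \ref{virtfree}, the space $U$ has an \'etale cover with free cotangent bundle. Any connected component of this cover is still an \'etale cover of $U$. Applying the previous paragraph to it gives (1).
\end{proof}

In low dimension the criterion can be made explicit. The following lemma is of a classical nature, and we include its proof.

\begin{lemma}\label{pic}
Suppose that $k=\bar\F_p$ and $|C^\times|\cong\Q$. If $U$ is a connected smooth affinoid curve, then $\Pic(U)$ is torsion.
\end{lemma}

\begin{proof}
By \cite{vdp}, the curve $U$ is an affinoid domain in a connected smooth projective curve $X$. Let $g$ be the genus of $X$ and let $J$ be its Jacobian. The set $S=X(C)\setminus U(C)$ is open and non-empty; choose $x_0\in S$. The restriction map $J(C)\ra\Pic(U)$ is surjective, since it sends $[x-x_0]$ to $[x]$ for $x\in U(C)$. Its kernel $H$ contains the image of $S^g$ under the Abel--Jacobi map $X^g\ra J$. This map is generically \'etale and $S^g$ is Zariski dense, so $H$ is an open subgroup.

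By uniformization \cite{bl}, the group $J(C)$ has subgroups $J^1\subset J^0$ with the following properties. The quotient $J(C)/J^0$ is the quotient of $|C^\times|^t$ by a lattice of rank $t$, for some $t$. The quotient $J^0/J^1$ is the group of $k$-points of a semi-abelian variety. The group $J^1$ consists of the points of a formal group in the maximal ideal of $C^\circ$. Our hypotheses make both quotients torsion. For $x\in J^1$ we have $p^nx\ra0$, so $p^nx\in H$ for large $n$. Hence $J(C)/H$ is torsion.
\end{proof}

\begin{cor}\label{lowdim}
Let $C$ be $\CC_p$ or $\CC_p^\flat$.
\begin{enumerate}
\item Any two connected smooth affinoid curves are commensurable.
\item A connected smooth affinoid surface is commensurable with $\B^2$ if and only if its canonical bundle is torsion.
\end{enumerate}
\end{cor}

\begin{proof}
For a curve $U$ we have $K_0(U)=\Z\oplus\Pic(U)$. By Lemma \ref{pic} and Theorem \ref{main}, every such curve is commensurable with $\B^1$. This proves (1).

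Let $U=\Sp A$ be a surface. The kernel of the map $K_0(A)\ra\Z\oplus\Pic(A)$ given by rank and determinant is generated by the classes $[A/\mfm]$ of closed points. By Theorem \ref{main}, it suffices to show that these classes are torsion. Choose a prime $\mfp\subset\mfm$ of height one. The normalization $A'$ of $A/\mfp$ is finite over $A$ and defines a connected smooth affinoid curve. By Lemma \ref{pic}, a point of this curve above $\mfm$ has torsion class in $K_0(A')$. The push-forward of this class is $[A/\mfm]$.
\end{proof}

\begin{exm}
The condition in Corollary \ref{lowdim}(2) is not automatic. Remove from $\PP^1\times\PP^1$ over $C^\circ$ a smooth relative curve of bidegree $(1,2)$. The complement is affine; let $U$ be the generic fiber of its completion. The canonical class $(-2,-2)$ has infinite order in $\Pic(\bar U)=\Z^2/\Z(1,2)$. By Lemma \ref{normalize}, no positive power of the canonical bundle of $U$ is free. So $U$ is not commensurable with $\B^2$.
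\end{exm}

\appendix

\section{An implicit function theorem}

We construct the retraction used in Theorem \ref{hprinciple}. Results of this kind go back to Kiehl \cite{kiehl} and Elkik \cite{elkik}. The technique of perturbing the coordinates of a map to a smooth affinoid, and then restoring the equations by the implicit function theorem, appears for perfectoid towers in \cite[Appendix A]{vezzani}.

Let $V=\Sp R\subset\B^n$ be a smooth closed subspace, with ideal $I\subset C\langle y\rangle$. Choose generators $g=(g_1,\ldots,g_m)$ of $I$ with coefficients in $C^\circ$. For $c\in C$ with $0<|c|<1$, put $N=\{|g|\leq|c|\}\subset\B^n$.

\begin{prop}\label{retraction}
If $|c|$ is small enough, there is a map $\rho\colon N\ra V$ which restricts to the identity on $V$.
\end{prop}

\begin{proof}
Since $V$ is smooth, the map $I/I^2\ra\bigoplus_iR\,dy_i$ has a left inverse $s$. Let $h_i\in I$ represent $-s(dy_i)$. Then
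\[
g_j+\sum_i(\partial_ig_j)h_i\in I^2\quad\text{for all }j.
\]
Write these elements as combinations of the products $g_ag_b$, and write the $h_i$ as combinations of the $g_a$. Let $M\geq1$ bound the norms of all the coefficients.

Let $B$ be an affinoid algebra and let $F\in(B^\circ)^n$ satisfy $|g(F)|\leq M^{-1}$. Put $F'=F+h(F)$. Then $F'\in(B^\circ)^n$, and Taylor's formula gives
\[
|F'-F|\leq M|g(F)|,\qquad|g(F')|\leq M^2|g(F)|^2.
\]
Take $|c|<M^{-2}$ and $B=\mcO(N)$, and iterate this step starting from $F=y$. The algebra $B$ is reduced, so it is complete for the spectral norm. The iteration therefore converges to a tuple $\rho\in(B^\circ)^n$ with $g(\rho)=0$. All the corrections vanish on $V$, so $\rho$ restricts to the identity there.
\end{proof}

\begin{lemma}\label{lipschitz}
For every $h\in\mcO(N)$ there is a constant $M_h$ such that
\[
|h(F)-h(F')|\leq M_h|F-F'|
\]
for every affinoid algebra $B$ and all maps $F,F'\colon\Sp B\ra N$.
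\end{lemma}

\begin{proof}
We have $\mcO(N)=C\langle y,w\rangle/(g-cw)$. Lift $h$ to a series $H(y,w)$. Then
\[
|h(F)-h(F')|\leq|H|\max\big(|F-F'|,\,|c|^{-1}|g(F)-g(F')|\big)\leq|H|\,|c|^{-1}|F-F'|.\qedhere
\]
\end{proof}

\end{document}
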